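\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[text={160mm,240mm},centering]{geometry}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\DD{\mathbb D}
\def\ep{\varepsilon}
\def\mean{\mathfrak m}
\def\cc{\mathscr C}
\def\uu{\mathscr U}
\def\mm{\mathscr M}
\def\sss{\mathfrak S}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\trdeg}{trdeg}

\title{On Lang's conjecture for doubling entire curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove, in every dimension, that a complex projective variety whose subvarieties are all of general type contains no entire curve whose area satisfies a doubling inequality. This is Lang's hyperbolicity conjecture for such curves. Neither genericity nor positivity of the cotangent bundle is assumed.
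\end{abstract}

\maketitle

\section{Introduction}

A projective variety $X$ is Kobayashi hyperbolic exactly when it contains no entire curve, that is, when every holomorphic map $\C\to X$ is constant \cite{Bro78}. The usual way to prove hyperbolicity is to show that the cotangent bundle, or a bundle of jet differentials, is positive. Brotbek and Deng \cite{BD18} did this for the complement of at least $n$ general hypersurfaces of large degree in a manifold of dimension $n$. Lang \cite{Lan86} conjectured that the positivity of canonical bundles is enough: \emph{if all subvarieties of $X$ are of general type, then $X$ is hyperbolic}.

We prove this conjecture for the entire curves whose area cannot jump from a disc to its double. Embed $X$ in $\P^N$ and measure areas with the Fubini--Study metric, counting multiplicities. Given a continuous increasing function $\Phi:[0,\infty)\to[0,\infty)$, a holomorphic map $f$ from a plane domain to $X$ is \emph{$\Phi$-doubling} if
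\[\area f(2B)\leqslant\Phi\big(\area f(B)\big)\]
for every disc $B$ whose double $2B$ lies in the domain. It is \emph{doubling} if this holds for some $\Phi$.

\begin{thmx}\label{A}
Let $X$ be a complex projective variety, of any dimension, all of whose subvarieties are of general type. Then $X$ contains no doubling entire curve. For every $\Phi$, the $\Phi$-doubling maps from the unit disc to $X$ form a normal family.
\end{thmx}

The variety may be singular and $\Phi$ may grow arbitrarily fast. The curve need not have bounded derivative, and no lower bound on its growth is imposed. One consequence is that, for the varieties in Lang's conjecture, semipositivity can replace strict positivity in the classical criteria.

\begin{corx}\label{B}
Let $X$ be a projective manifold all of whose subvarieties are of general type. If $\Omega_X$ is Griffiths semipositive, or more generally if $X$ has a continuous $k$-jet metric of nonpositive curvature for some $k$, then $X$ is hyperbolic.
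\end{corx}

Theorem \ref{A} falls short of Lang's conjecture: we cannot remove the doubling hypothesis. Nor do we prove that a doubling curve in a variety of general type is itself algebraically degenerate. The subvariety that we produce comes from a limit of its reparametrizations.

Let us compare this with earlier work. McQuillan \cite{McQ98} excluded Zariski dense entire leaves of foliations on surfaces of general type, and Brunella \cite{Bru99} isolated the role of the normal bundle in that proof. Guo, Hou and Xie recently proved the Green--Griffiths--Lang conjecture and a sharp second main theorem for all surfaces \cite{GHXa,GHXb}. They use that one differential equation on a surface defines a foliation by curves on a jet space. In higher dimension these conjectures are open. The known results concern generic varieties, as in \cite{BD18,GHXc}, or require more structure, such as the curvature condition of \cite{TP26}. One obstacle is that the differential equations given by Demailly's theorem \cite{Dem11} may form an underdetermined system, which defines no foliation by curves.

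Here is an outline of the proof. We pass to a limit curve $f$ whose own limits satisfy no new differential equation. Counting zeros along $f$ then gives a degree to vector bundles over the differential field $K$ of $f$. Let $P\subset\Omega_K$ be the part of the cotangent space with positive Harder--Narasimhan slopes. It is nonzero if the Zariski closure of $f$ is of general type.

The main step is to show that $P$ has finite dimension. This follows from two opposite estimates. Since the Zariski closure is not uniruled, its cotangent space lies in a subspace whose slopes are almost nonnegative. The proof adapts the algebraicity arguments of Bost \cite{Bos01} and Bogomolov--McQuillan \cite{BM16}, and uses a theorem of Campana--P\u aun \cite{CP19}. On the other hand, each new derivative of $f$ adds a quotient of almost nonpositive degree. This rests on Demailly's averaging over jet orders. We use it through an auxiliary polynomial, as is done for surfaces in \cite[\S2]{GHXb}, where the concentration of row degrees is credited to OpenAI's work on Witt jets.

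Thus $P$ is the conormal space of an algebraic foliation tangent to $f$, and it has positive degree. Bott's connection and the residue theorem show that this degree is nonpositive, provided the residues have the right sign at the singular points. We prove that they do for almost all passages of $f$ through these points, by a Liouville type argument. No reduction of singularities of foliations is needed for this.

Section \ref{se:geometry} constructs the field $K$ and its slopes. Section \ref{se:main} proves the main results. Section \ref{se:hyp} discusses the doubling hypothesis, and Section \ref{se:arcs} proves the inequality for residues.

\section{The geometry of doubling curves}\label{se:geometry}

\subsection{Conventions}
Varieties are irreducible and defined over $\C$. Subvarieties have positive dimension and may be the whole variety. The Kodaira dimension $\kappa$ is that of a resolution. We write $\DD$ for the unit disc.

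In this section $X\subset\P^N$ contains no rational curve, and $f_0:\C\to X$ is a $\Phi$-doubling entire curve. Every entire curve in $X$ then has infinite area. By Brody's lemma, a family of holomorphic maps to $X$ with locally bounded area is normal.

\subsection{A minimal curve}\label{ss:minimal}
Let $\mathscr E$ be the set of nonconstant locally uniform limits of affine reparametrizations of $f_0$. Its members are $\Phi$-doubling. For $g\in\mathscr E$ and $z\in\C$, let $r_g(z)$ be the radius of the disc centered at $z$ on which $g$ has area $1$, and put $g_z(w)=g(z+r_g(z)w)$. The doubling inequality shows that
\[\mathscr E_1=\{g\in\mathscr E\mid \area g(\DD)=1\}\]
is compact.

Let $I(g)\subset\C\{x_0,\dots,x_N\}$ consist of the differential polynomials which vanish on every local lift to $\C^{N+1}$ of every local reparametrization of $g$. It is a radical differential ideal. Such ideals satisfy the ascending chain condition, by the Ritt--Raudenbush theorem \cite{Kap57}. We fix $f\in\mathscr E$ with $I(f)$ maximal. Then
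\[\mm=\{g\in\mathscr E_1\mid I(g)\supset I(f)\}=\{g\in\mathscr E_1\mid I(g)=I(f)\}\]
is compact and contains every $f_z$.

We may assume that $x=x_1/x_0$ is a nonconstant meromorphic function along $f$. Put $D=d/dx$. Let $K$ be the field of meromorphic functions on $\C$ generated by the functions $D^j(x_i/x_0)$ along $f$. A polynomial in these functions becomes a differential polynomial after multiplication by powers of $x_0$ and of $x_0x_1'-x_1x_0'$. So it vanishes along $g\in\mm$ if and only if it vanishes along $f$. Every $a\in K^*$ therefore defines a nonzero meromorphic function $a(g)$ for every $g\in\mm$.

\begin{lem}\label{compact}
For $a\in K^*$ there is a constant $C$ such that the following hold for all $g\in\mm$.
\begin{enumerate}
\item The functions $a(g)$ and $x(g)'$ have at most $C$ zeros and poles in $\DD$, counted with multiplicity.
\item On some circle $|w|=t$, with $2/3\leqslant t\leqslant5/6$, these two functions, their inverses and their derivatives are bounded by $C$.
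\item If $a\notin\C$, the spherical area of $a(g)$ on $\frac14\DD$ is at least $1/C$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $g_\nu\to g$ in $\mm$. The functions under consideration are quotients of holomorphic functions which converge to nonzero limits. Moreover $a(g)$ is nonconstant if $Da\neq0$. Hence each assertion holds uniformly near $g$, the first by Hurwitz's theorem. We conclude by compactness.
\end{proof}

\subsection{Mean values}
The function $r=r_f$ is $1$-Lipschitz. Choose a maximal family of discs $B_i=B(z_i,r(z_i))$ such that the discs $\frac14B_i$ are disjoint. The discs $\frac23B_i$ cover $\C$. On $\frac{11}{12}B_i$ the function $r$ is comparable to $r(z_i)$, so each of these discs meets a bounded number of the others.

The metric $|dz|/r$ has infinite area. Ahlfors' length--area argument \cite{Ahl35} gives radii $R_n\to\infty$ for which the length of the circle $|z|=R_n$ is negligible compared with the enclosed area. Put $I_n=\{i\mid |z_i|<R_n\}$. If the closure of $\frac56B_i$ meets this circle, then $\frac{11}{12}B_i$ contains either the whole circle or an arc of length bounded below. The number of such $i$ is therefore $o(\#I_n)$.

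Call $b:\C\to\mathbb R$ \emph{tempered} if the sums $\sum_{z\in B_i}|b(z)|$ are bounded. Its \emph{mean} is
\[\mean(b)=\lim_n\frac1{\#I_n}\sum_{|z|<R_n}b(z),\]
where the limit is taken along a fixed nonprincipal ultrafilter. The mean of a set is that of its indicator function.

\begin{lem}\label{mean}
Let $a\in K^*$.
\begin{enumerate}
\item The functions $\ord_za$ and $\ord_zx'$ are tempered and have mean zero.
\item If $a\notin\C$, the pole divisor of $a$ has positive mean.
\item There is a partition of $\C$ into sets $C_i\subset\frac56B_i$ such that
\[\sum_{z\in C_i}\res_z(a\,dx)=O(1),\qquad\sum_{i\in I_n}\sum_{z\in C_i}\res_z(a\,dx)=o(\#I_n).\]
\end{enumerate}
\end{lem}
\begin{proof}
Lemma \ref{compact} gives temperedness, and a radius $t_i$ for each $f_{z_i}$. Put $C_i=t_iB_i\setminus\bigcup_{j<i}t_jB_j$. Consider the forms $da/a$, $dx'/x'$, $a\,dx$ and $d^c\log(1+|a|^2)$. Their integrals over any arc of $\partial(t_iB_i)$ are uniformly bounded. So their integrals are $O(1)$ over $\partial C_i$, and $o(\#I_n)$ over the boundary of $\bigcup_{i\in I_n}C_i$. The residue theorem gives (1) and (3). Stokes' formula and Lemma \ref{compact}(3) give (2).
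\end{proof}

\subsection{Slopes}
A \emph{model} is a smooth projective variety $Y$ whose function field is given as a subfield of $K$. It carries a Zariski dense curve $f_Y:\C\to Y$. For a divisor $\Delta$ on $Y$ put
\[\alpha\cdot\Delta=\mean(\ord f_Y^*\Delta).\]
This number vanishes on principal divisors and is nonnegative on effective ones. It vanishes if $\Delta\equiv0$, since $A+m\Delta$ is then ample for $A$ ample and all $m\in\mathbb Z$. So $\alpha$ is a movable class on $Y$ \cite{BDPP}.

A \emph{bundle} is a vector bundle $E$ on a model. We regard it as a $K$-vector space, together with the notion of holomorphic section of $f_Y^*E$ at each $z\in\C$. Its degree is $\alpha\cdot c_1(E)$, and its slope is its degree divided by its rank. Every $K$-subspace of $E$ becomes a subbundle on a higher model, so subspaces and quotients are again bundles. The numbers $\mu_{\max}$ and $\mu_{\min}$ refer to all $K$-subspaces and $K$-quotients. A $K$-linear map $\varphi$ of bundles is \emph{admissible} if $(x')^j\varphi$ is holomorphic on $\C$ for some integer $j$.

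\begin{lem}\label{slopes}
\begin{enumerate}
\item Every bundle $E$ has a Harder--Narasimhan filtration. We write $E^{\geqslant\lambda}$ and $E^{>\lambda}$ for the largest subspaces with $\mu_{\min}\geqslant\lambda$ and $\mu_{\min}>\lambda$.
\item An admissible bijection does not decrease the degree. Admissible maps respect these filtrations.
\item We have $\mu_{\min}(E\otimes F)\geqslant\mu_{\min}(E)+\mu_{\min}(F)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) This is as in \cite[\S4.3]{CM20}. Slopes of subspaces are bounded above, and
\[\deg(E_1+E_2)+\deg(E_1\cap E_2)\geqslant\deg E_1+\deg E_2.\]
Take a sequence of subspaces whose slopes tend to $\mu_{\max}$, of constant rank as large as possible. The sum of two late terms has slope close to $\mu_{\max}$, so these terms coincide. Thus $\mu_{\max}$ is attained, and the usual construction applies.

(2) Take determinants and use $\mean(\ord x')=0$.

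(3) Choose a model on which a given quotient of $E\otimes F$ is a quotient bundle. Torsion free quotient sheaves of $E$ and $F$ on this model have $\alpha$-slopes at least $\mu_{\min}(E)$ and $\mu_{\min}(F)$. Minimal slopes with respect to a movable class add under tensor products \cite[Theorem 4.2]{GKP16}.
\end{proof}

\subsection{Contact forms}
We view the bundles $\Omega_Y$ as $K$-subspaces of $\Omega_K=\Omega_{K/\C}$. If $Y'$ dominates $Y$, the inclusion $\Omega_Y\subset\Omega_{Y'}$ is admissible. Let $\cc\subset\Omega_K$ be the kernel of $\theta\mapsto\theta(D)$, and put $\cc_Y=\cc\cap\Omega_Y$. Since $x'\theta(D)=\theta(f_Y')$, this evaluation is an admissible map from $\Omega_Y$ to the trivial line bundle. Hence
\begin{equation}\label{taut}
\Omega_Y^{>0}\subset\cc_Y.
\end{equation}

The Lie derivative along $D$ acts on $\cc$ by $\nabla\theta=i_Dd\theta$. The forms $\vartheta(a)=da-(Da)\,dx$ span $\cc$, and $\nabla\vartheta(a)=\vartheta(Da)$. So $\cc$ is a finitely generated module over the Noetherian ring $K[D]$ of differential operators.

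\begin{lem}\label{derive}
Let $\pi:Y'\to Y$ be a morphism of models, and let $E'\subset\cc_Y$ be a subbundle of $\pi^*\Omega_Y$. For every subspace $E\subset E'$, the map $\nabla:E\to\Omega_{Y'}/E$ is admissible. In particular, if $\mu_{\min}(E)\geqslant\lambda$ in $\Omega_Y$, then $\mu_{\min}(E+\nabla E)\geqslant\lambda$ in $\Omega_{Y'}$.
\end{lem}
\begin{proof}
A local frame $(\theta_i)$ of $E'$ consists of regular $1$-forms on $Y'$. If the $c_i\in K$ are holomorphic at $z$, then so is
\[x'\nabla\Big(\sum c_i\theta_i\Big)=\sum c_i'\theta_i+\sum c_i\,i_{f_{Y'}'}d\theta_i.\qedhere\]
\end{proof}

\subsection{A residue inequality}
The following statement is proved in Section \ref{se:arcs}.

\begin{prop}\label{residue}
Let $Y$ be a model. Let $P\subset\cc_Y$ be a subspace of rank $q\geqslant1$, defined over $\C(Y)$ and integrable. Let $\omega$ be a rational generator of $\det P$, and write $d\omega=\eta\wedge\omega$ with $\eta$ rational. Then, outside a set of points $z$ of mean zero, $\res_zf_Y^*\eta$ is an integer and
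\[\res_zf_Y^*\eta\geqslant\ord_z\omega.\]
Here $\omega$ is viewed as a meromorphic section of $f_Y^*\Omega_Y^q$.
\end{prop}

\section{Proof of the main results}\label{se:main}

\subsection{The main technical result}
\begin{thm}\label{technical}
Let $X$ be a projective variety without rational curves, and let $f_0:\C\to X$ be a doubling entire curve. Then some nonconstant limit of affine reparametrizations of $f_0$ has a Zariski closure of Kodaira dimension at most $0$.
\end{thm}

\begin{proof}[Theorem \ref{technical} implies Theorem \ref{A} and Corollary \ref{B}]
The first assertion of Theorem \ref{A} is immediate. If the $\Phi$-doubling discs did not form a normal family, Brody's rescaling would give a $\Phi$-doubling entire curve.

In Corollary \ref{B}, a continuous $k$-jet metric is a continuous function $\|\cdot\|\geqslant0$ on $J_kX$ which is homogeneous under rescaling of the parameter and positive on jets with nonzero first derivative. It has nonpositive curvature if $\log\|j_kg\|$ is subharmonic for every holomorphic disc $g$. A Griffiths semipositive metric on $\Omega_X$ gives an example with $k=1$.

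Suppose that $X$ is not hyperbolic. On the compact set of maps $g:\C\to X$ with $|g'|\leqslant1$, the function $\|j_kg(0)\|$ attains a positive maximum. For a maximizer, $\|j_kg\|$ is constant by the maximum principle. So no limit of translates of $g$ is constant, and the areas of $g$ on unit discs lie between two positive constants. Thus $g$ is doubling, against Theorem \ref{A}.
\end{proof}

To prove Theorem \ref{technical}, take $f$ as in \S\ref{ss:minimal}, and let $Z$ be a resolution of its Zariski closure. This is a model. \emph{We assume that $\kappa(Z)\geqslant1$} and seek a contradiction. The variety $Z$ is then not uniruled. Lemma \ref{mean}(2), applied to a nonconstant ratio of pluricanonical forms, gives $\alpha\cdot K_Z>0$. Hence
\begin{equation}\label{nonzero}
\Omega_Z^{>0}\neq0.
\end{equation}

\subsection{Positive tangent directions}

\begin{prop}\label{lower}
For every $\ep>0$ there is a model $Y$ dominating $Z$ such that $\Omega_Z\subset\Omega_Y^{\geqslant-\ep}$.
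\end{prop}

\begin{proof}
Let $Q=\bigcup_Y\Omega_Y^{\geqslant-\ep}$, a directed union, and let $\uu\subset\operatorname{Der}_\C(K)$ be its annihilator. The image $U_Y$ of $\uu$ in $T_Y$ is the annihilator of $Q\cap\Omega_Y$. It is therefore the image of $T_{Y'}^{>\ep}$ for any sufficiently high model $Y'$. Thus
\begin{equation}\label{Upos}
\mu_{\min}(U_Y)>\ep\quad\text{on every model }Y.
\end{equation}
We must show that $p=\dim U_Z$ is zero. Suppose that $p>0$.

\emph{Step 1: $\uu$ is a Lie algebra.} Let $E=\Omega_Y^{\geqslant-\ep}$ be a subbundle on $Y'$. The map $E\to\Lambda^2U_{Y'}^*$ given by $\theta\mapsto d\theta|_\uu$ is $K$-linear and admissible. Its target has $\mu_{\max}<-2\ep$, so it vanishes. Hence $Q$ annihilates $[\uu,\uu]$.

\emph{Step 2: algebraicity.} Let $H$ be very ample on $Z$, and put $h=\alpha\cdot H$ and $S_m=H^0(Z,mH)$. Fix a nonzero $s_0\in S_1$. In the trivial bundle $S_m^*\otimes K$, let $\Lambda_j$ be spanned by the functionals
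\[s\longmapsto\delta_1\cdots\delta_i(s/s_0^m),\qquad i\leqslant j,\quad\delta_1,\dots,\delta_i\in\uu.\]
Let $r_j$ be the rank of $\Lambda_j/\Lambda_{j-1}$, and let $\Lambda=\bigcup_j\Lambda_j$.

The line $\Lambda_0$ has degree $-mh$. On a model $Y$ where $\Lambda_j$ is a subbundle, differentiation gives an admissible surjection
\[U_Y\otimes(\Lambda_j/\Lambda_{j-1})\longrightarrow\Lambda_{j+1}/\Lambda_j.\]
So $\mu_{\min}(\Lambda_j/\Lambda_{j-1})\geqslant j\ep-mh$. Since $\deg\Lambda\leqslant0$, we obtain $\sum jr_j\leqslant(mh/\ep)\sum r_j$. The indices $j\leqslant2mh/\ep$ thus account for at least half of $\dim\Lambda$.

Modulo $\Lambda_{j-1}$, the functional given by $\delta_1\cdots\delta_j$ is $K$-multilinear in the $\delta_i$. It is symmetric by Step 1, and it vanishes when $\delta_j$ kills $\C(Z)$. Hence $r_j\leqslant\dim S^jU_Z$, and $\dim\Lambda=O(m^p)$.

Let $k\subset K$ be the field of constants of $\uu$. The annihilator of $\Lambda$ in $S_m\otimes K$ is stable under $\uu$, so its reduced echelon basis is defined over $k$. It follows that $\dim\Lambda$ is the dimension of the $k$-span of $S_m/s_0^m$ in $K$. Therefore $k\C(Z)$ has transcendence degree at most $p$ over $k$.

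Choose a finitely generated subfield $k_1\subset k$ with the same property, algebraically closed in $F=k_1\C(Z)$. On a model $Y$ of $F$, the foliation $\mathscr F$ defined by $k_1$ has rank at most $p$ and contains $U_Y$. So its generic fiber, extended to $K$, is $U_Y$, and this space maps isomorphically onto $U_Z$.

\emph{Step 3: the singular fibers.} The degree of $U_Y$ may exceed that of the sheaf $\mathscr F$, and we must make the difference small. By \cite[Theorem 2.1]{AK00}, the extension $F/k_1$ is induced by a toroidal morphism $\pi:Y\to S$ of smooth projective varieties with simple normal crossing boundaries. Let $\Sigma$ be the reduced preimage of the boundary $\Sigma_S$. Then $\mathscr F$ is the kernel of the surjection $T_Y(-\log\Sigma)\to\pi^*T_S(-\log\Sigma_S)$. In particular it is a subbundle of $T_Y(-\log\Sigma)$.

A foliation with positive minimal slope for a movable class has rationally connected algebraic leaves \cite[Theorem 1.1]{CP19}. The leaves of $\mathscr F$ are not contracted in $Z$, and $Z$ is not uniruled. Hence $\mu_{\min}(\mathscr F)\leqslant0$.

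Fix an integer $L$. As long as two components of the total transform of $\Sigma$ have multiplicity less than $L$ and meet, blow up their intersection. This process stops, because only finitely many monomial divisors have multiplicity less than $L$, and each step separates a pair for good. Let $Y'$ be the resulting model. The logarithmic tangent bundle is unchanged by these blow-ups.

Near $f_{Y'}(z)$, let $y_1\cdots y_s=0$ be the reduced transform of $\Sigma$. Order the components so that all but the first have multiplicity at least $L$. Put $b(z)=L^{-1}\ord_zf_Y^*\Sigma$, so that $\ord_zy_i\leqslant b(z)$ for $i\geqslant2$. Let $\delta\in U_{Y'}$ be holomorphic at $z$. Then $\delta y_i/y_i$ has order at least $-b(z)$ for $i\geqslant2$. The same holds for $i=1$, because $\delta$ kills a local equation of $\Sigma_S$, which is a unit times a monomial involving every $y_i$. So $\delta$ has order at least $-b(z)$ as a section of $\mathscr F$. Consequently
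\[\mu_{\min}(U_{Y'})\leqslant\mu_{\min}(\mathscr F)+\mean(b)\leqslant L^{-1}\alpha\cdot\Sigma.\]
For large $L$ this contradicts \eqref{Upos}.
\end{proof}

\subsection{The stable quotient}\label{ss:stable}
Let $Y_0$ be a model dominating $Z$. Put $F_0=\C(Y_0)$ and $F_{j+1}=F_j(DF_j)$, and let $\cc_j$ be the $K$-span of $\vartheta(F_j)$. This space is defined over $F_{j+1}$, and it equals $\cc_Y$ for every model $Y$ of $F_j$. Moreover $\cc_{j+1}=\cc_j+\nabla\cc_j$. So $\nabla$ induces surjections $\cc_j/\cc_{j-1}\to\cc_{j+1}/\cc_j$, and there is $j_0$ such that
\[\dim\cc_j/\cc_{j-1}=\trdeg(F_j/F_{j-1})=\rho\qquad(j>j_0)\]
is constant. We have $\rho\leqslant\dim Z$, because $F_0$ involves only finitely many derivatives of elements of $\C(Z)$.

\begin{prop}\label{upper}
Let $j>j_0$, and let $Y$ be any model of $F=F_j$. Then $V^*=\Omega_Y/\cc_{j-1}$ has degree at most $0$.
\end{prop}

\begin{proof}
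Put $r=\rho+1$, the rank of $V^*$, and $d=\dim Y$. Embed $Y$ in a projective space, and consider the finite set formed by $x$ and all ratios of nonzero homogeneous coordinates. A \emph{basis} is a tuple $u=(u_1,\dots,u_r)$ from this set whose differentials form a basis of $V^*$. Any two bases are joined by a chain in which one element is exchanged at a time. For every $z\in\C$, some basis is holomorphic at $z$ and gives a frame of $V^*$ there.

\emph{Step 1: jet polynomials.} In this step regard $x',x'',\dots$ as indeterminates, and differentiate $a\in K$ by $a'=x'Da$. Let $\partial_b^u$ be the derivations of $F$ which annihilate $\cc_{j-1}$ and are dual to the $du_b$. Then $a'=\sum_b(\partial^u_ba)u_b'$ for $a\in F$. Hence the ring
\[R=F\big[u_b^{(i)}\mid1\leqslant b\leqslant r,\ 1\leqslant i\leqslant k\big]\subset K[x',\dots,x^{(k)}]\]
does not depend on $u$. Its fraction field is $F_{j+k}(x',\dots,x^{(k)})$, of transcendence degree $kr$ over $F$. So $R$ is a polynomial ring in the $u_b^{(i)}$. Give $u_b^{(i)}$ weight $i$. The $b$-th \emph{row degree} of a monomial $u^I$ is its degree in $u_b',\dots,u_b^{(k)}$, and $|I|$ denotes its total degree.

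Choose an effective ample divisor $\Delta$, and write $L(t)=H^0(Y,\lfloor t\rfloor\Delta)\subset F$. For $\Delta$ large, $L(1)$ contains all the $u_b$ and all Jacobians between bases, and each $\partial_b^u$ maps $L(t)$ into $L(t+1)$. If $v$ is another basis, then $u_b^{(i)}$ is a sum of terms
\begin{equation}\label{chain}
(\partial^v_{b_1}\cdots\partial^v_{b_l}u_b)\,v_{b_1}^{(i_1)}\cdots v_{b_l}^{(i_l)},\qquad i_1+\dots+i_l=i,
\end{equation}
whose coefficients lie in $L(2l)$. The coefficient of $v^{I'}$ in $u^I$ therefore lies in $L(2|I'|)$.

\emph{Step 2: an auxiliary polynomial.} Fix $0<\ep<1$. Put $h_k=\sum_{i\leqslant k}1/i$ and $M=\lfloor mh_k/(kr)\rfloor$. Call a monomial \emph{balanced} if its row degrees all lie within $\ep M$ of $M$. Fix a basis $u$. We claim that, for $k$ large and then $m$ large, there is a nonzero polynomial
\[A=\sum_Ic_Iu^I,\qquad c_I\in L(\ep M),\]
of weight $m$, whose expansion in every basis contains only balanced monomials.

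Let $N_m$ be the number of monomials of weight $m$. There are at least $c(\ep M)^dN_m$ unknowns. For each basis, an unbalanced monomial $v^{I'}$ imposes at most $C(M+|I'|)^d$ linear conditions. Here $c$ and $C$ depend only on $Y$ and $\Delta$.

As $m\to\infty$, the row degrees of a random monomial, divided by $M$, converge in law to
\[\xi_b=\frac{kr}{h_k}\sum_{i=1}^k\frac{t_{b,i}}i,\]
where $(t_{b,i})$ is uniformly distributed on the simplex $\sum t_{b,i}=1$. We can write $t_{b,i}=e_{b,i}/e$, where the $e_{b,i}$ are independent exponential variables of mean $1$, and their sum $e$ is independent of $(t_{b,i})$. The variable $h_k^{-1}\sum_ie_{b,i}/i$ has mean $1$, variance at most $2/h_k^2$, and $n$-th moment at most $n!$. It follows that $\xi_b\to1$ in probability as $k\to\infty$, and that $\mathbb E(\xi_b^n)\leqslant n!$. Hence
\[\mathbb E\Big(\big(1+\textstyle\sum_b\xi_b\big)^d\,\mathbf 1_{\{\max_b|\xi_b-1|\geqslant\ep\}}\Big)\longrightarrow0.\]
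So there are fewer conditions than unknowns, which proves the claim.

\emph{Step 3: changes of basis.} Define $J_v$ by $du_1\wedge\dots\wedge du_r=J_v\,dv_1\wedge\dots\wedge dv_r$ in $\det V^*$. We show that the coefficients of $A$ in the basis $v$ lie in $J_v^ML(C_1\ep M)$, with $C_1$ independent of $\ep$, $k$ and $m$.

It suffices to examine one exchange, say $v=(u_1,\dots,u_{r-1},v_r)$. Then $u_r^{(i)}$ is the sum of $J_vv_r^{(i)}$ and of other terms \eqref{chain}. Each of the latter either has $l\geqslant2$ or involves one of the first $r-1$ rows. Consider a contribution of a balanced $u$-monomial to a balanced $v$-monomial. The total degree increases by at most $2r\ep M$, and so does the degree in the first $r-1$ rows. So at most $4r\ep M$ of the other terms are used, and their lengths $l$ add up to at most $6r\ep M$. The contribution therefore lies in $J_v^nL(12r\ep M)$, with $|n-M|\leqslant(4r+1)\ep M$. Our assertion follows by induction along a chain of exchanges.

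\emph{Step 4: evaluation.} Substitute in $A$ the jet at $t=0$ of
\[t\longmapsto f(z+t+\tau_2t^2+\dots+\tau_kt^k).\]
The result is a polynomial in $\tau$ whose coefficients are meromorphic in $z$. Let $\beta(z)$ be the order at $z$ of the section $du_1\wedge\dots\wedge du_r$ of $\det V^*$. Apply Step 3 to a basis which is holomorphic and gives a frame at $z$. Every coefficient then has order at least
\[M\beta(z)-C_1\ep M\ord_zf_Y^*\Delta.\]

The substitution replaces $x^{(i)}$ by $i!\,\tau_ix'$ plus terms which involve only $\tau_2,\dots,\tau_{i-1}$. So the leading coefficient for the lexicographic order $\tau_k>\dots>\tau_2$ has the form $a\,(x')^n$ with $a\in K^*$. Its order has mean zero by Lemma \ref{mean}. Therefore $\deg V^*=\mean(\beta)\leqslant C_1\ep\,\alpha\cdot\Delta$. We let $\ep$ tend to $0$.
\end{proof}

\subsection{The positive part of the cotangent space}
Put $P=\bigcup_Y\Omega_Y^{>0}$. By \eqref{taut} and Lemma \ref{derive}, it is a $K[D]$-submodule of $\cc$.

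\begin{prop}\label{finite}
The $K$-vector space $P$ has finite dimension.
\end{prop}

\begin{proof}
The module $P$ is finitely generated. If its dimension is infinite, it contains an element $\theta$ whose derivatives $\nabla^i\theta$ are linearly independent. There is $\lambda>0$ such that $\theta\in\Omega_Y^{\geqslant\lambda}$ on all sufficiently high models. Choose $\ep>0$ with $(2\dim Z+1)\ep<\lambda$. By Proposition \ref{lower}, there is a model $Y_0$ such that
\[\theta\in P_0:=\Omega_{Y_0}^{\geqslant\lambda},\qquad\Omega_Z\subset Q_0:=\Omega_{Y_0}^{\geqslant-\ep}.\]

Put $E_0=Q_0\cap\cc$. The line $Q_0/E_0$ has degree at most $0$, since it maps admissibly onto the trivial line bundle. A quotient of $E_0$ of rank $s$ thus has degree at least $-\ep(s+1)$, so $\mu_{\min}(E_0)\geqslant-2\ep$. Also $E_0$ contains $\cc_Z$, and hence generates the module $\cc$.

We use the notation of \S\ref{ss:stable}. Choose models $Y_{j+1}\to Y_j$ of the fields $F_{j+1}$ on which $\cc_j$ is a subbundle of the pull-back of $\Omega_{Y_j}$. Put $P_j=\sum_{i\leqslant j}\nabla^iP_0$ and $E_j=\sum_{i\leqslant j}\nabla^iE_0$. By Lemma \ref{derive}, the subspaces $P_j\subset E_j\subset\cc_j$ of $\Omega_{Y_j}$ have minimal slopes at least $\lambda$, $-2\ep$ and $\mu_{\min}(\cc_0)$ respectively. Moreover $\dim P_j>j$, and $E_j\supset\cc_{j-c}$ for some constant $c$. Filtering the bundle $W_j=\cc_j/\cc_{j_0}$ by the images of $P_j$ and $E_j$, we find
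\begin{equation}\label{growth}
\deg W_j\geqslant(\lambda-2\rho\ep)j-O(1).
\end{equation}

We now bound the graded pieces $\cc_l/\cc_{l-1}$ of $W_j$, for $j_0<l\leqslant j$. If $l<j$, then $\cc_l$ is defined over $F_j$. By Lemma \ref{derive}, the bijection $\nabla:\cc_l/\cc_{l-1}\to\cc_{l+1}/\cc_l$ is admissible when its target is computed on a higher model of $F_j$. Iterating, we bound the degree of $\cc_l/\cc_{l-1}$ by that of $\cc_j/\cc_{j-1}$ on some model $Y$ of $F_j$ dominating $Y_j$. On this model
\[\deg(\cc_j/\cc_{j-1})=\deg V^*-\deg(\Omega_Y/\cc_j)\leqslant\ep.\]
Indeed $\deg V^*\leqslant0$ by Proposition \ref{upper}, and $Q_0$ maps admissibly onto the line $\Omega_Y/\cc_j$. So $\deg W_j\leqslant\ep j$, which contradicts \eqref{growth} for large $j$.
\end{proof}

\subsection{Proof of Theorem \ref{technical}}
By \eqref{nonzero} and Proposition \ref{finite}, the space $P$ is nonzero and equals $\Omega_Y^{>0}$ on all sufficiently high models. Choose such a $Y$ over whose function field $P$ is defined, and let $P$ become a subbundle on $Y'$. Exterior differentiation gives an admissible map $P\to\Lambda^2(\Omega_{Y'}/P)$. Its source has $\mu_{\min}>0$ and its target has $\mu_{\max}\leqslant0$. So it vanishes, and $P$ is integrable.

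Take $\omega$ and $\eta$ as in Proposition \ref{residue}, and apply Lemma \ref{mean}(3) to $f_Y^*\eta=\eta(D)\,dx$. Along the ultrafilter, all but $o(\#I_n)$ of the sets $C_i$ with $i\in I_n$ satisfy
\[\sum_{z\in C_i}\ord_z\omega\leqslant\sum_{z\in C_i}\operatorname{Re}\res_zf_Y^*\eta.\]
On the remaining sets both sides are $O(1)$. Summing over $I_n$, we obtain $\deg P=\mean(\ord\omega)\leqslant0$. This is impossible, since $P=\Omega_Y^{>0}\neq0$.\qed

\section{On the doubling hypothesis}\label{se:hyp}

Linear curves in abelian varieties are doubling, so the value $\kappa=0$ occurs in Theorem \ref{technical}. The Weierstrass function gives a doubling curve in every rational curve.

When $X$ contains no rational curve, the hypothesis can be read in terms of normal families. An entire curve fails to be doubling exactly when some sequence of its affine reparametrizations is normal on a disc but not on the whole plane. By Theorem \ref{A}, \emph{every} entire curve in a counterexample to Lang's conjecture has such a sequence.

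The hypothesis enters the proof only through the compactness of $\mm$, but Lemma \ref{mean} has no direct analogue without it. For the curve $x=e^z$ in $\P^1$, the form $dx/(x-1)$ has residue $1$ at each point of $2\pi i\mathbb Z$ and has no other pole. Its residues in a large disc add up to a quantity comparable to the area. They are balanced by the boundary integral over the right half-plane, where the curve is almost constant. To treat all entire curves by our method, one would have to control such boundary terms for the form $\eta$, in regions where the curve stays near the singular set of the foliation. We do not know how to do this.

\section{Arcs through the singular set}\label{se:arcs}

In this section we prove Proposition \ref{residue}. If the inequality failed often, the corresponding arcs of $f$ would lie in a formal subvariety of positive codimension. An auxiliary polynomial would then have too many zeros along $f$.

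\subsection{Orders of formal solutions}
\begin{lem}\label{orders}
Let $k$ be a field of characteristic zero, let $B\in t^{-c}M_m(k[[t]])$, and put $N_0=2^mc+1$. Consider all nonzero solutions of systems $w'=\tilde Bw$, where $\tilde B\equiv B$ modulo $t^{N_0}$, and where $w$ and $\tilde B$ are Laurent series over any extension of $k$. The orders of these solutions form a finite set.
\end{lem}
\begin{proof}
Otherwise take $m+1$ solutions $t^{n_i}v_i$ over a common extension, with $\ord v_i=0$ and $n_{i+1}-n_i>N_0$. The operator $\Theta=t\frac d{dt}-tB$ lowers orders by at most $c$, and $(\Theta+n_i)v_i\equiv0$ modulo $t^{N_0}$. Put $a_s=\ord(v_1\wedge\dots\wedge v_s)$. We show by induction that $a_s\leqslant(2^{s-1}-1)c$, which is absurd for $s=m+1$.

Write $v_{s+1}=\sum_{i\leqslant s}c_iv_i+v$ with $\ord v=a_{s+1}-a_s$. We may assume that this order is positive, possibly infinite. Then $-a_s\leqslant\min_i\ord c_i\leqslant0$. The series $\tilde c_i=tc_i'+(n_{s+1}-n_i)c_i$ has the same order as $c_i$, so $\ord\sum\tilde c_iv_i\leqslant a_s$. Applying $\Theta+n_{s+1}$ to the expression for $v_{s+1}$ gives
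\[\ord\sum\tilde c_iv_i\geqslant\min(N_0-a_s,\ a_{s+1}-a_s-c).\]
Since $N_0>2a_s$, we obtain $a_{s+1}\leqslant2a_s+c$.
\end{proof}

\subsection{An auxiliary polynomial}
The next proof uses the recursion of Hurwitz \cite{Hur89}, in the form given in \cite{Mal89}. The bound on its denominators is a function field version of a theorem of Popken \cite{Pop35}.

\begin{lem}\label{liouville}
Let $U\subset\C^m$ be an affine variety of dimension $d\geqslant2$, and let $k$ be a finitely generated extension of $\C$. Let $\gamma\in U(k[[t]])$ have coordinates which are differentially algebraic over $k(t)$. Assume that $\gamma$ embeds $\C(U)$ in $k((t))$, and that the residue field $k_\gamma\subset k$ of the induced valuation has transcendence degree at most $d-2$. Then, for every $L$ and all large $\ell$, there is a polynomial $s$ of degree at most $\ell$, nonzero on $U$, with $\ord s(\gamma)\geqslant L\ell$.
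\end{lem}
\begin{proof}
Put $\Theta=t\frac d{dt}$. A coordinate $w$ of $\gamma$ satisfies a polynomial equation $A(t,w,\Theta w,\dots,\Theta^rw)=0$ whose derivative with respect to the last variable is nonzero at $w$. Let $\nu$ be the least order at $w$ of the derivatives of $A$ with respect to the variables $\Theta^iw$. For $n_0>\nu$ write $w=w_0+t^{n_0}b$, where $w_0$ is a polynomial of degree at most $n_0$ and $b=\sum_{n\geqslant1}b_nt^n$. Taylor's formula, divided by $t^{n_0+\nu}$, gives
\[\chi(\Theta)b=t\,Q(t,b,\Theta b,\dots,\Theta^rb),\]
where $\chi\neq0$ and $Q$ are polynomials over $k$. For $n_0$ large, $\chi$ has no positive integer root.

Choose a smooth projective variety with function field $k$. Choose on it a very ample effective divisor $\Gamma$ which bounds the poles of the coefficients of $w_0$, $\chi$ and $Q$, for all $m$ coordinates. Let $\Gamma_j$ be the sum, over the coordinates, of the effective divisors $\operatorname{div}\chi(j)+\Gamma$. Put
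\[G_n=n\Gamma+\sum_{j\leqslant n}\lfloor n/j\rfloor\Gamma_j.\]
Then $G_n+G_{n'}\leqslant G_{n+n'}$ and $G_{n-1}+\Gamma+\Gamma_n\leqslant G_n$. By induction, the poles of $b_n$ are bounded by $G_n$. If $\deg s\leqslant\ell$, the poles of the coefficient of $t^n$ in $s(\gamma)$ are therefore bounded by $\ell\Gamma+G_n$. For $n\leqslant L\ell$, this divisor is linearly equivalent to $l\Gamma$ with $l=O(\ell\log\ell)$.

Let $V_n$ be the space of these coefficients, for those $s$ with $\ord s(\gamma)\geqslant n$. Ratios of elements of $V_n$ lie in $k_\gamma$. A general linear section of dimension $\trdeg k_\gamma$ dominates a variety with function field $k_\gamma$, so restriction to this section is injective on $V_n$. Hence $\dim V_n=O((\ell\log\ell)^{d-2})$. Vanishing to order $L\ell$ thus imposes $O(\ell^{d-1}\log^{d-2}\ell)$ conditions. The polynomials of degree at most $\ell$ on $U$ form a space of dimension at least $\ell^d/d!$, and the lemma follows.
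\end{proof}

\subsection{Proof of Proposition \ref{residue}}
Let $\sss$ be the set of points where the assertion fails. It lies in the preimage of a divisor, so its mean is defined. Suppose that $\mean(\sss)>0$. After shrinking $\sss$, we may assume that $f_Y(\sss)$ lies in an affine open set $U$, which we embed as a closed subvariety of $\C^m$.

\emph{Step 1: formal leaves.} Let $p=\dim Y-q\geqslant1$. Choose $\xi_1,\dots,\xi_p\in\mathscr O(U)$ whose differentials form a basis of $\Omega_Y/P$. The dual vector fields $\partial_1,\dots,\partial_p$ span the foliation and commute. Choose a polynomial $\Delta$, nonzero on $U$, such that $\Delta\partial_i$, $\Delta\eta$ and $\Delta\omega$ are regular, and such that $\omega$ does not vanish where $\Delta\neq0$. Then $\Delta$ vanishes on $f_Y(\sss)$. By Lemma \ref{mean}(1), the orders of $\Delta$ and $\Delta\omega$ at the points of $\sss$ are bounded by an integer $e$.

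For $z\in\sss$ put $\gamma_z(t)=f_Y(z+t)$. By the $N$-jet of a series we mean its class modulo $t^N$. Given $N>2e$ and $\varphi\in\C^p$, let $\xi_{z,\varphi}(t)$ be the Taylor polynomial of $\xi(\gamma_z)$ of degree less than $N$, plus $t^N\varphi$. Define an arc $\gamma_{z,\varphi}\in U(\C[\varphi][[t]])$ by
\[a(\gamma_{z,\varphi})=\sum_{\beta\in\mathbb N^p}\frac{(\partial^\beta a)(\gamma_z)}{\beta!}\big(\xi_{z,\varphi}-\xi(\gamma_z)\big)^\beta,\qquad a\in\mathscr O(U).\]
The term of index $\beta$ has order at least $(N-2e)|\beta|$. So the sum converges, and $\gamma_{z,\varphi}$ has the same $(N-2e)$-jet as $\gamma_z$. Substituting a suitable power series for $\varphi$ gives back $\gamma_z$. Since $\gamma_z$ is tangent to the foliation and the $\partial_i$ commute, $w=\gamma_{z,\varphi}$ solves
\begin{equation}\label{ode}
w'=\sum_{i=1}^p(\xi_{z,\varphi})_i'\,\frac{\Psi_i(w)}{\Delta(w)},
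\end{equation}
where $\Psi_i$ is a polynomial vector field extending $\Delta\partial_i$.

\emph{Step 2: a generic arc.} The difference of two solutions $w,\tilde w$ of \eqref{ode} satisfies a linear system. Its matrix is a polynomial in $\xi_{z,\varphi}'$, $w$ and $\tilde w$, divided by $\Delta(w)\Delta(\tilde w)$. Take $N_0$ as in Lemma \ref{orders} with $c=2e$, and put $N_1=N_0+4e+1$. Suppose that $N\geqslant N_1$ and that both solutions have the $N_1$-jet of $\gamma_z$. Then this matrix has a pole of order at most $2e$, and that jet determines it modulo $t^{N_0}$.

In the space of $N_1$-jets, choose a minimal closed set $S_1$ which contains the jet of $\gamma_z$ for a set $\sss_1\subset\sss$ of positive mean. It is irreducible. Apply Lemma \ref{orders} at its generic point, and let $l$ bound the resulting orders.

Fix $N$ with $N-2e>\max(N_1,l)$. Choose in the same way a minimal closed set $S$ of $N$-jets, for a set $\sss_2\subset\sss_1$ of positive mean. Then $S$ is irreducible and dominates $S_1$. The points of $\sss_2$ whose jets lie in a given proper closed subset of $S$ have mean zero.

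Put $k=\C(S\times\C^p)$. The generic point of $S\times\C^p$ defines an equation \eqref{ode} over $k$, together with an initial $(N-2e)$-jet. By the choice of $l$, this problem has at most one solution over any extension of $k$.

Call an ultrafilter on $\sss_2\times\C^p$ \emph{generic} if all its members have Zariski dense image in $S\times\C^p$. Every subset with dense image belongs to such an ultrafilter. The corresponding ultrapower of $\C$ contains $k$, and the arcs $\gamma_{z,\varphi}$ define a solution over it. By uniqueness, this solution $\gamma$ lies in $U(k[[t]])$ and does not depend on the ultrafilter. Its coordinates are differentially algebraic over $k(t)$, by \eqref{ode}.

\emph{Step 3: the arc $\gamma$ is thin.} We claim that for every $L$ there is a polynomial $s$, nonzero on $U$ and of degree at most $\ell$ for some $\ell\geqslant1$, with $\ord s(\gamma)\geqslant L\ell$.

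This is clear if $\gamma$ lies in a proper closed subset of $U$. Otherwise $\gamma$ defines a valuation of $\C(Y)$, for which $\Delta$ has positive order. Put $d=\dim Y$. By Lemma \ref{liouville}, it suffices to exclude that the residue field has transcendence degree $d-1$.

Suppose that it does. Choose units $a_1,\dots,a_{d-1}$ with algebraically independent residues $\bar a_j$, and derivations $\delta_i$ of $k$ with $\det(\delta_i\bar a_j)\neq0$. Let the $\delta_i$ act on $k((t))$ coefficientwise. The Jacobian of $(a_1,\dots,a_{d-1},\log\Delta)$ with respect to $(\delta_1,\dots,\delta_{d-1},t\frac d{dt})$ has nonzero constant term. So $\gamma'$ and the vectors $\delta_i\gamma$ span the tangent space. Since $\gamma'$ is tangent to the foliation, we may reorder the $\delta_i$ so that
\[W=\omega(\delta_1\gamma,\dots,\delta_q\gamma)\neq0.\]

The vectors $\delta_i\gamma$ have no pole, so $\ord W\geqslant\ord\omega(\gamma)$. We have $i_{\gamma'}\omega=0$ and $d\omega=\eta\wedge\omega$, and $d/dt$ commutes with the $\delta_i$. Cartan's formula therefore gives $W'=\eta(\gamma')W$. Hence the residue of $\eta(\gamma')\,dt$ is the integer $\ord W$, which is at least $\ord\omega(\gamma)$.

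The same then holds for some $\gamma_{z,\varphi}$ with $z\in\sss_2$. Both the residue and the order depend only on the $N_1$-jet, so it holds for $\gamma_z$. This contradicts $z\in\sss$ and proves the claim.

\emph{Step 4: counting zeros.} Take $s$ as in Step 3. The set of pairs $(z,\varphi)$ with $\ord s(\gamma_{z,\varphi})<L\ell$ belongs to no generic ultrafilter, so its image in $S\times\C^p$ is not dense. Hence, for all $z\in\sss_2$ outside a set of mean zero, $s(\gamma_{z,\varphi})$ vanishes to order at least $L\ell$ identically in $\varphi$. Substituting a power series for $\varphi$, we find that $s\circ f_Y$ vanishes to order at least $L\ell$ at $z$.

The zeros of $s\circ f_Y$ thus have mean at least $L\ell\,\mean(\sss_2)$. Its poles have mean at most $C\ell$, where $C$ depends only on the coordinates of $U$. These two means are equal by Lemma \ref{mean}(1). For $L>C/\mean(\sss_2)$ this is a contradiction.\qed

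\end{document}
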